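# Product-free sets and Kneser's inequality in compact Lie groups of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gowers's conjecture that measurable product-free subsets of $SU(n)$ have exponentially small measure. For large $n$ our bound is $0.877^n$. It also holds in $SO(n)$, where there are product-free sets of measure $0.866^n$. We then prove the high-rank form of Kneser's inequality: in $SO(n)$,
$$\mu(AB)\ge \min\big\{1-o(1),\ 2^{n/2-o(n)}\sqrt{\mu(A)\mu(B)}\big\}$$
for sets of arbitrary measure, and the rate $2^{n/2}$ is optimal. We deduce a Brunn–Minkowski inequality whose exponent is proportional to the rank. The inequalities hold in all compact connected semisimple Lie groups.

## 1. Introduction

Let $G$ be a compact connected group with Haar probability measure $\mu$. Kneser [Kn] in the abelian case, and Kemperman [Kem] in general, proved that nonempty compact sets satisfy
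$$\mu(AB)\ge\min\{\mu(A)+\mu(B),\,1\}.\tag{1}$$
Tao [T1] showed that in abelian groups, near equality in (1) comes only from homomorphisms onto the circle, apart from degenerate cases. Jing and Tran [JT1] extended this to nonabelian groups. A semisimple group has no such homomorphism, so one wants to know what replaces (1). Two regimes have been studied.

**Very small sets.** Machado [Ma], following the work of Jing, Tran and Zhang [JTZ] on $SO(3)$, proved the Breuillard–Green conjecture for compact Lie groups. If $d$ is the least codimension of a proper closed subgroup, then
$$\mu(AB)^{1/d}\ge(1-\varepsilon)\big(\mu(A)^{1/d}+\mu(B)^{1/d}\big)$$
provided that both measures are sufficiently small in terms of $G$ and $\varepsilon$. The sharp Brunn–Minkowski inequality for locally compact groups [JT2] has no smallness assumption, but it is trivial for compact groups.

**Large sets.** A set $A$ is *product-free* if $AA\cap A=\emptyset$. Kedlaya [Ked] and Gowers [G] asked how large a measurable product-free subset of $SU(n)$ can be. Gowers proved the bound $n^{-1/3}$ and conjectured that the answer is exponentially small. The best previous bound is $\exp(-cn^{1/3})$, due to Ellis, Kindler, Lifshitz and Minzer [EKLM], who also treat other compact Lie groups and give Brunn–Minkowski type estimates for large sets. They deduce their bound from a mixing theorem, and show that for mixing the exponent $1/3$ cannot be improved.

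### Results

From now on, $G$ is a nontrivial compact connected semisimple Lie group, and $h=h(G)$ is the least Coxeter number of a simple factor of its Lie algebra. Thus
$$h(SU(n))=n,\qquad h(Sp(n))=2n,\qquad h(SO(n))\in\{n-1,n-2\}.$$

**Theorem 1 (Gowers's conjecture).** *If $h$ is sufficiently large, every measurable product-free set $A\subset G$ has $\mu(A)\le0.877^{\,h}$. Consequently $\mu(A)\le e^{-ch}$ for all $G$, where $c>0$ is an absolute constant.*

This follows from a result about three sets. For $k\ge1$ put
$$\sigma_k=\log2-1+k\log(1+1/k).$$
Then $\sigma_1=\log(4/e)$, and $\sigma_k\to\log2$ as $k\to\infty$.

**Theorem 2.** *Let $k\ge1$ and $0<\sigma<\sigma_k$. There are $h_0$ and $L$ such that the following holds when $h\ge h_0$. If $A,B,C\subset G$ are measurable and*
$$\mu(A)\mu(B)\mu(C)^k\ge e^{-\sigma h},$$
*then $1_A*1_B*1_C\ge e^{-Lh}$ everywhere. In particular $ABC=G$.*

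The next two theorems apply to sets of arbitrary measure. By inner regularity they extend to measurable sets, with inner measure for $AB$.

**Theorem 3.** *For every $\varepsilon\in(0,1)$ there are $\eta>0$ and $h_0$ such that, if $h\ge h_0$, all compact $A,B\subset G$ satisfy*
$$\mu(AB)\ge\min\Big\{1-e^{-\eta h},\ (\sqrt2-\varepsilon)^h\sqrt{\mu(A)\mu(B)}\Big\}.$$
*For $G=SO(n)$ the constant $\sqrt2$ is optimal.*

**Theorem 4 (Brunn–Minkowski inequality).** *For every $\rho\in(0,1)$ there are $c>0$ and $h_0$ such that, if $h\ge h_0$ and $m=ch$, all nonempty compact $A,B\subset G$ satisfy*
$$\mu(AB)^{1/m}\ge\min\big\{\mu(A)^{1/m}+\mu(B)^{1/m},\ \rho\big\}.$$

For bounded $h$, inequality (1) gives the same conclusion with $m=1$.

### Sharpness

Fix a unit vector $v$, and let $A_a$ be the set of $g\in SO(n)$ that move $v$ through an angle at most $a$. Then $A_aA_b\subset A_{a+b}$, and $\mu(A_a)=(\sin a)^{n+o(n)}$ for $0<a<\pi/2$.

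In particular, $A_{\pi/4}$ has measure $2^{-n/2+o(n)}$ and its square has measure at most $1/2$. This proves the optimality claim in Theorem 3. It also identifies $2^{-n/2}$ as the exact exponential threshold above which every subset of $SO(n)$ has a square of measure $1-o(1)$.

Gowers's set $\{g:\operatorname{Re}\langle gv,v\rangle<-1/2\}$ is product-free. Together with Theorem 1, it shows that for large $n$ the supremum of the measures of product-free sets lies

- between $0.866^n$ and $0.877^n$ in $SO(n)$;
- between $(3/4-o(1))^n$ and $0.877^n$ in $SU(n)$.

In Theorem 4, the order of $m$ is optimal. Indeed, $G$ has a proper closed subgroup of codimension $O(h)$, and thin neighbourhoods of it have doubling $2^{O(h)}$.

We do not determine the exact rate in Theorem 1, the optimal constant in Theorem 3 for $SU(n)$ and $Sp(n)$, or the optimal $c$ in Theorem 4.

### Method

We minimise a regularised count of the solutions of $xyz=1$, minus an explicit function of the three measures. The second variation at a minimiser shows that the gradients of the three functions must be strongly correlated.

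On the other hand, the left gradient of $f*g$ is an average of gradients of $f$, while its right gradient is an average of gradients of $g$. At a point $z$ the two differ by $\operatorname{Ad}(z)$. So strong correlation requires $\operatorname{Ad}(z)$ to align two prescribed vectors, and this is exponentially unlikely.

The second variation is an infinitesimal version of the submodularity argument of Ruzsa used in [T1, §2]. It is also close in spirit to the differential inequality for isoperimetric profiles [BP]. To pass from large sets to all sets, we use Borell's heat-flow method [Bo, BH]. Theorem 4 uses in addition the flattening argument of Bourgain and Gamburd [BG].

## 2. The gradient of a convolution

### Notation

Give the Lie algebra $\mathfrak g$ the negative of the Killing form, and give $G$ the corresponding bi-invariant metric. Integrals over $G$ are with respect to $\mu$. Let $P_t=e^{t\Delta}$ be the heat semigroup. It is convolution with a central function. Put
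$$T(f_1,f_2,f_3)=f_1*f_2*f_3(1)=\iint f_1(x)f_2(y)f_3\big((xy)^{-1}\big)\,dx\,dy .$$
This form is invariant under cyclic permutations of its arguments.

For an irreducible representation $\pi$ of dimension $d_\pi$, let $f_\pi$ be the corresponding Peter–Weyl component of $f$. Plancherel's formula gives
$$\|(f*g)_\pi\|_2\le d_\pi^{-1/2}\|f_\pi\|_2\|g_\pi\|_2.\tag{2}$$
Since $G$ is semisimple, it has only finitely many irreducible representations of each dimension. Hence $T$ is weakly continuous on bounded subsets of $L^2(G)^3$. We use (2) only qualitatively.

For $0<s<1$ define
$$\theta(s)=\sup_{X,Y\in\mathfrak g,\ |X|=|Y|=1}\ \int_G\big(\langle X,\operatorname{Ad}(z)Y\rangle-s\big)_+\,dz .$$

**Lemma 5.** *Let $f,g:G\to[0,1]$ be Lipschitz, and let $0<s<1$. Then*
$$|\nabla(f*g)|^2\le s\,(|\nabla f|*g)\,(f*|\nabla g|)+E,$$
*where $E\ge0$ and $\int E\le\theta(s)\,\|\nabla f\|_1\|\nabla g\|_1$.*

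*Proof.* Define $\mathfrak g$-valued gradients by
$$\langle\nabla^\ell f(x),X\rangle=\tfrac{d}{dt}\big|_{t=0}f(e^{tX}x),\qquad \langle\nabla^r f(x),X\rangle=\tfrac{d}{dt}\big|_{t=0}f(xe^{tX}).$$
Both have length $|\nabla f(x)|$, and $\nabla^\ell f(x)=\operatorname{Ad}(x)\nabla^rf(x)$. For $F=f*g$ we have
$$\nabla^\ell F(z)=\int\nabla^\ell f(x)\,g(x^{-1}z)\,dx,\qquad \nabla^rF(z)=\int f(zy^{-1})\,\nabla^rg(y)\,dy .$$
Since $|\nabla F(z)|^2=\langle\nabla^\ell F(z),\operatorname{Ad}(z)\nabla^rF(z)\rangle$, it follows that
$$|\nabla F(z)|^2=\iint\big\langle\nabla^\ell f(x),\operatorname{Ad}(z)\nabla^rg(y)\big\rangle\,g(x^{-1}z)f(zy^{-1})\,dx\,dy .$$
As $0\le f,g\le1$, the asserted inequality holds with
$$E(z)=\iint\Big(\big\langle\nabla^\ell f(x),\operatorname{Ad}(z)\nabla^rg(y)\big\rangle-s|\nabla f(x)||\nabla g(y)|\Big)_+dx\,dy .$$
Integrating first in $z$ gives the bound on $\int E$. ∎

To estimate $\theta$, we use two standard facts. Let $z$ be Haar distributed in $SO(n)$, $SU(n)$ or $Sp(n)$. Regard it as an $n\times n$ matrix over $\mathbb R$, $\mathbb C$ or $\mathbb H$, and let $\nu=1,2,4$ respectively.

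**(F1)** (Gromov–Milman concentration; see [Me, Chapter 5].) If $\varphi$ is $K$-Lipschitz for the Hilbert–Schmidt Riemannian metric, then
$$\mathbb P(|\varphi-\mathbb E\varphi|>u)\le2\exp(-cnu^2/K^2),$$
where $c>0$ is absolute.

**(F2)** (See [F, §3.8].) For $n\ge2r$, the upper left $r\times r$ corner $M$ of $z$ has density proportional to
$$\prod_{i=1}^r(1-s_i^2)^{\nu(n-2r+1)/2-1}$$
on the set of contractions. Here $s_1\ge\dots\ge s_r$ are the singular values of $M$.

For fixed $r$, the normalising factor in (F2) is $n^{O(1)}$, as one sees by integrating over a ball of radius $n^{-1/2}$.

**Lemma 6.** *Let $I\subset(0,1)$ be compact and let $\eta>0$. If $h$ is large in terms of $I$ and $\eta$, then*
$$\theta(s)\le e^{\eta h}(1-s)^h\qquad\text{for all }s\in I.$$

*Proof.* We may assume that $e^\eta(1-s)<1$ on $I$. Decomposing $X$ and $Y$ along the simple factors gives
$$\langle X,\operatorname{Ad}(z)Y\rangle=\sum_j|X_j||Y_j|\,Z_j,\qquad\sum_j|X_j||Y_j|\le1,$$
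where $Z_j$ is the same expression for unit vectors in the $j$th factor. By convexity of $u\mapsto(u-s)_+$, it suffices to treat simple $\mathfrak g$. As $\theta$ depends only on $\mathfrak g$ and $h$ is large, we may take $G$ to be $SO(n)$, $SU(n)$ or $Sp(n)$, with the Hilbert–Schmidt inner product. It suffices to bound the probability that $\langle X,zYz^*\rangle>s$.

Fix small $\varepsilon,\rho>0$. Write $X=X'+X''$, where $X'$ is the part of $X$ with singular values greater than $\rho$. Write $Y=Y'+Y''$ in the same way. The matrices $X'$ and $Y'$ are skew-Hermitian, have norm at most $1$, and have rank at most $r=\lceil\rho^{-2}\rceil$. By invariance of Haar measure, we may assume that both are supported on the first $r$ coordinates. Then
$$\langle X,zYz^*\rangle=\langle X',MY'M^*\rangle+\varphi(z),\qquad \varphi(z)=\langle X'',zYz^*\rangle+\langle X',zY''z^*\rangle .$$

The function $\varphi$ is $4\rho$-Lipschitz, because $X''$ and $Y''$ have operator norm at most $\rho$. The left side has mean zero, so $|\mathbb E\varphi|\le\mathbb E s_1^2\le r^2/n$. By (F1), we can choose $\rho$ in terms of $\varepsilon$ and $I$ so that, for large $n$,
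$$\mathbb P(|\varphi|>\varepsilon)\le(1-s)^h\qquad(s\in I).$$

Over $\mathbb C$ and $\mathbb H$ we have $\langle X',MY'M^*\rangle\le s_1^2$, and $h=\nu n/2$. Over $\mathbb R$, skew-symmetric matrices have zero diagonal, so the singular value decomposition gives $\langle X',MY'M^*\rangle\le s_1s_2$. In this case $h=n+O(1)$ and
$$(1-s_1^2)(1-s_2^2)\le(1-s_1s_2)^2.$$
In all three cases, (F2) therefore gives
$$\mathbb P\big(\langle X',MY'M^*\rangle>s-\varepsilon\big)\le n^{O(1)}(1-s+\varepsilon)^h .$$
Taking $\varepsilon$ small in terms of $\eta$ and $I$ proves the lemma. ∎

## 3. Proofs of Theorems 1 and 2

Fix $k$ and $\sigma$ as in Theorem 2, and put $(k_1,k_2,k_3)=(1,1,k)$. Unless stated otherwise, implied constants in this section depend only on $k$ and $\sigma$.

### Step 1. The comparison function

The function
$$R(x)=\log\frac{(1+x)(k+x)}{2(k+1)x}$$
decreases strictly from $\infty$ to $0$ on $(0,1]$. Direct integration gives $\int_0^1R=\sigma_k$. Its inverse $\xi:[0,\infty)\to(0,1]$ is smooth on $(0,\infty)$ and also has integral $\sigma_k$.

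Choose $\eta>0$ so that $\sigma':=\int_\eta^\infty\xi>\sigma$. Define $w:[0,\sigma')\to[0,\infty)$ by
$$S=\int_0^{w(S)}\xi(v+\eta)\,dv .$$
Then $w$ is smooth, $w(0)=0$, and $w(S)\to\infty$ as $S\to\sigma'$. Moreover,
$$w'>1,\qquad R(1/w')=w+\eta .$$
Fix $S_1\in(\sigma,\sigma')$ with $w(S_1)\ge\sigma+w(\sigma)+2$.

For $\alpha\in(0,1]^3$, put $S(\alpha)=h^{-1}\sum_ik_i\log(1/\alpha_i)$. When $S(\alpha)\le S_1$, define
$$\Psi(\alpha)=(\alpha_1\alpha_2\alpha_3)^{1/2}\,e^{-hw(S(\alpha))/2}.$$
Since $w(S)\ge S$ and $k\ge1$,
$$\Psi(\alpha)\le\alpha_1\alpha_2\alpha_3.\tag{3}$$
The logarithmic derivatives of $\Psi$ satisfy
$$q_i:=\frac{\partial\log\Psi}{\partial\log\alpha_i}=\frac{1+k_iw'}2,\qquad \frac{\partial^2\log\Psi}{\partial\log\alpha_i\,\partial\log\alpha_j}=O(1/h).\tag{4}$$

Set $c_i=1-1/q_i$. With $x=1/w'$ we have $c_i=(k_i-x)/(k_i+x)$. Thus $c_1=c_2$, and
$$1-c_1c_3=e^{-R(x)}=e^{-w-\eta}.\tag{5}$$
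For $0\le S\le S_1$, the $q_i$ are bounded and the $c_i$ lie in a fixed compact subset of $(0,1)$.

### Step 2. The variational problem

Let $\varepsilon\in(0,1/6)$ be a small constant, to be chosen in Step 5. For measurable $f_1,f_2,f_3:G\to[0,1]$, write $\alpha_i=\int f_i$. On the triples with $\alpha_1\alpha_2\alpha_3^k\ge e^{-hS_1}$, define
$$\mathcal F(f_1,f_2,f_3)=T(f_1,f_2,f_3)-\Psi(\alpha)\Big(1-\varepsilon\sum_i\frac1{\alpha_i}\int f_i^2\Big).$$
The factor in parentheses lies in $[1/2,1]$.

**Claim.** *For large $h$, we have $\mathcal F\ge-e^{-hw(S_1)/2}$.*

The claim implies Theorem 2. For the indicators of $A,B,C$ we have $S(\alpha)\le\sigma$, so $\Psi(\alpha)\ge e^{-h(\sigma+w(\sigma))/2}$. Therefore
$$T(1_A,1_B,1_C)\ge\big(\tfrac12-e^{-h}\big)\,e^{-h(\sigma+w(\sigma))/2}.$$
Translating $C$ gives the same lower bound for $1_A*1_B*1_C$ at every point.

We now prove the claim. The domain of $\mathcal F$ is weakly compact in $L^2(G)^3$, and $\mathcal F$ is weakly lower semicontinuous. So there is a minimiser $(f_1,f_2,f_3)$. Suppose that it violates the claim.

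Then $S(\alpha)<S_1$, because $\mathcal F\ge-e^{-hw(S(\alpha))/2}$. Also, no $f_i$ is almost everywhere constant, since otherwise $T=\alpha_1\alpha_2\alpha_3$ and (3) gives $\mathcal F\ge0$. From now on, $\Psi,w,q_i,c_i$ are evaluated at this minimiser.

### Step 3. First variation and regularity

With indices modulo $3$, put
$$V_i(x)=f_{i+1}*f_{i+2}(x^{-1}),\qquad\kappa_i=2\varepsilon\Psi/\alpha_i .$$
Thus $T=\int f_iV_i$. The $L^2$-gradient of $\mathcal F$ with respect to $f_i$ is $V_i+\kappa_if_i-\tau_i$, for some constant $\tau_i$. The constraint on $S$ is inactive, so minimality gives
$$f_i=\min\Big\{1,\ \Big(\frac{\tau_i-V_i}{\kappa_i}\Big)_+\Big\}\tag{6}$$
almost everywhere. We take (6) to hold everywhere.

We show next that each $f_i$ is Lipschitz. No quantitative bound is needed, so constants in this paragraph may depend on $G$ and on the minimiser. Let $p_t$ be the heat kernel, and put
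$$\mathcal D_t(f)=\langle f-P_tf,f\rangle=\tfrac12\iint p_t(x,y)\,|f(x)-f(y)|^2\,dx\,dy .$$
By (6), $\mathcal D_t(f_i)\le\kappa_i^{-2}\mathcal D_t(V_i)$. Separating the finitely many representations of dimension at most $D$ and applying (2) to the others, we get
$$\mathcal D_t(V_i)\le C_D\,t+D^{-1}\mathcal D_t(f_{i+1}).$$
Taking $D=2\max_i\kappa_i^{-2}$ shows that $\max_i\mathcal D_t(f_i)/t$ is bounded as $t\to0$. Hence each $f_i$ has first derivatives in $L^2$. A convolution of two $L^2$ functions is continuous, so $V_i\in C^1$. By (6), $f_i$ is Lipschitz.

On $U_i=\{0<f_i<1\}$ we have $\nabla V_i=-\kappa_i\nabla f_i$. Outside $U_i$ we have $\nabla f_i=0$ almost everywhere. Therefore
$$\Gamma:=-\int\langle\nabla f_i,\nabla V_i\rangle=\kappa_i\int|\nabla f_i|^2 .\tag{7}$$
The number $\Gamma$ does not depend on $i$. Indeed, it is the derivative at $t=0$ of $\int(P_tf_i)V_i$, and this integral equals $P_t(f_1*f_2*f_3)(1)$ because the heat kernel is central. Since $G$ is connected and $f_i$ is not constant, $\Gamma>0$.

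### Step 4. Second variation

Let $u_i$ be bounded functions, each of constant sign and vanishing outside $U_i$. Put $t_i=\alpha_i^{-1}\int u_i$. Write $T_{ij}(u_i,u_j)$ for $T(f_1,f_2,f_3)$ with $f_i,f_j$ replaced by $u_i,u_j$.

The second derivative of $r\mapsto\mathcal F(f+ru)$ at $r=0$ is nonnegative. If each $u_i$ vanishes outside $\{1/N<f_i<1-1/N\}$, this holds because the variation is admissible for small $|r|$. The general case follows by letting $N\to\infty$.

Along this variation, $\alpha_i$ becomes $\alpha_i(1+rt_i)$. By (4),
$$\frac{d^2}{dr^2}\Big|_{r=0}\Psi=\Psi\Big[\Big(\sum_iq_it_i\Big)^2-\sum_iq_it_i^2+O(|t|^2/h)\Big].$$
Since $\int f_i^2\le\alpha_i$ and $|\int f_iu_i|\le|t_i|\alpha_i$, we also have
$$\frac{d^2}{dr^2}\Big|_{r=0}\Big(\frac{\varepsilon\Psi}{\alpha_i}\int(f_i+ru_i)^2\Big)=\kappa_i\int u_i^2+O(\varepsilon\Psi|t|^2).$$
Consequently, for some positive $\zeta=O(\varepsilon+1/h)$,
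$$\sum_i\kappa_i\int u_i^2+2\sum_{i<j}T_{ij}(u_i,u_j)\ \ge\ \Psi\Big[\sum_ib_i^2t_i^2+2\sum_{i<j}q_iq_jt_it_j\Big],\tag{8}$$
where $b_i=q_i\sqrt{c_i-\zeta}$. For small $\varepsilon$ and large $h$, the $b_i$ are real and bounded away from zero.

Put
$$a_i=\frac1{\alpha_i}\int|\nabla f_i|,\qquad J_{ij}=T_{ij}\big(|\nabla f_i|,|\nabla f_j|\big).$$
First take $u_i=|\nabla f_i|$, with the other two variations zero. Then (7) and (8) give
$$\Psi\, b_i^2a_i^2\le\Gamma .\tag{9}$$
Next take $u_i=|\nabla f_i|$ and $u_j=-|\nabla f_j|$, with the third variation zero. This gives
$$2\Gamma-2J_{ij}\ge\Psi\big(b_i^2a_i^2+b_j^2a_j^2-2q_iq_ja_ia_j\big)\ge-2\Psi\,(q_iq_j-b_ib_j)\,a_ia_j .$$
By (9), $\Psi a_ia_j\le\Gamma/(b_ib_j)$. Hence
$$J_{ij}\le\frac{q_iq_j}{b_ib_j}\,\Gamma=\frac{\Gamma}{\sqrt{(c_i-\zeta)(c_j-\zeta)}} .\tag{10}$$

### Step 5. The contradiction

Define $s$ by $1-s=e^{-w-\eta/2}$. It lies in a fixed compact subset of $(0,1)$. By (5), the difference $c_1c_3-s$ is bounded below by a positive constant. By Lemma 6, for large $h$,
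$$\theta(s)\,e^{hw}\le e^{-\eta h/4}.\tag{11}$$

Apply Lemma 5 to $f_1*f_2$. By (7) and the Cauchy–Schwarz inequality,
$$\Gamma\le\int|\nabla f_3|(z^{-1})\,|\nabla(f_1*f_2)(z)|\,dz\le\sqrt{sJ_{13}J_{23}}+\|\nabla f_3\|_2\Big(\int E\Big)^{1/2}.$$
By (7), (9) and the identity $\Psi^2=\alpha_1\alpha_2\alpha_3e^{-hw}$, the square of the last term is at most
$$\frac{\Gamma\alpha_3}{2\varepsilon\Psi}\cdot\theta(s)\,\alpha_1\alpha_2a_1a_2\le\Gamma^2\,\frac{\theta(s)e^{hw}}{2\varepsilon b_1b_2}.$$
Now use (10) and (11), and divide by $\Gamma$. We obtain
$$1\le\sqrt{\frac{s}{(c_1-\zeta)(c_3-\zeta)}}+O\big(\varepsilon^{-1/2}e^{-\eta h/8}\big).$$
Choose $\varepsilon$ so small that, for all large $h$, the first term is at most a fixed number less than $1$. The inequality then fails for large $h$. This proves the claim, and with it Theorem 2. ∎

*Proof of Theorem 1.* If $A$ is product-free, then $T(1_A,1_A,1_{A^{-1}})=0$. By Theorem 2, $\mu(A)^{2+k}<e^{-\sigma h}$ for each fixed $\sigma<\sigma_k$ and all large $h$. For $k=4/3$,
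$$\exp\big(-\sigma_k/(2+k)\big)=0.8765\ldots<0.877 .$$
For bounded $h$, use the bound $\mu(A)\le1/2$, which holds because $A$ and $aA$ are disjoint for $a\in A$. ∎

## 4. From large sets to all sets

Call a triple $(A,B,C)$ of measurable sets *null* if $T(1_A,1_B,1_C)=0$. For $\lambda,\delta\in(0,1)$, define
$$M_\lambda(\delta)=\sup\big\{\mu(A)^\lambda\mu(B)^{1-\lambda}:\ (A,B,C)\text{ is null and }\mu(C)\ge1-\delta\big\}.$$

This is also the supremum over compact $A,B$ with $\mu(AB)\le\delta$. In one direction, take $C=(G\setminus AB)^{-1}$. In the other, given a null triple, the open set $D=\{1_A*1_B>0\}$ has measure at most $1-\mu(C)$. If $x$ and $y$ are density points of $A$ and $B$, then $x$ is a density point of both $A$ and $xyB^{-1}$, so $xy\in D$. Now approximate the sets of density points from inside by compact sets. In particular, $M_\lambda(\delta)\le\delta$.

**Proposition 7.** *For every $G$ and $\lambda$, the function $M_\lambda(\delta)/\delta$ is nondecreasing on $(0,1)$.*

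Thus an expansion bound at one scale holds at all smaller scales. We use the following form of Borell's maximum principle argument [Bo, BH].

**Lemma 8.** *Let $A,B$ be measurable, and let $D=\{1_A*1_B>0\}$. For $t>0$ and $x,y\in G$,*
$$P_t1_D(xy)\ge\big(P_{\lambda^2t}1_A(x)\big)^\lambda\big(P_{(1-\lambda)^2t}1_B(y)\big)^{1-\lambda}.$$

*Proof.* First let $f,g,H$ be positive continuous functions with $H(xy)\ge f(x)^\lambda g(y)^{1-\lambda}$. Put
$$u=\log P_{\lambda^2t}f,\qquad v=\log P_{(1-\lambda)^2t}g,\qquad W=\log P_tH,$$
and let
$$Z(t,x,y)=W(xy)-\lambda u(x)-(1-\lambda)v(y).$$

At a minimum of $Z(t,\cdot,\cdot)$, the first-order conditions give
$$|\nabla W|=\lambda|\nabla u|=(1-\lambda)|\nabla v|.$$
Take second derivatives along $r\mapsto(xe^{\lambda rX},e^{(1-\lambda)rX}y)$, and sum over an orthonormal basis of $\mathfrak g$. This gives
$$\Delta W-\lambda^3\Delta u-(1-\lambda)^3\Delta v\ge0.$$
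So at such a minimum,
$$\partial_tZ\ge|\nabla W|^2-\lambda^3|\nabla u|^2-(1-\lambda)^3|\nabla v|^2=0 .$$
Since $Z\ge0$ at $t=0$, it follows that $Z+\epsilon(1+t)$ has no first zero, for any $\epsilon>0$. Thus $Z\ge0$ for all $t$. By adding small constants to the three functions and using uniform continuity, the conclusion extends to nonnegative continuous $f,g,H$.

Now let $A_0,B_0$ be compact sets of density points of $A,B$, so that $A_0B_0\subset D$. Choose continuous $f,g:G\to[0,1]$ that equal $1$ on $A_0,B_0$ respectively and satisfy $\operatorname{supp}f\cdot\operatorname{supp}g\subset D$. Choose a continuous $H$ with $0\le H\le1_D$ that equals $1$ on this product. Apply the first part, and let $A_0,B_0$ exhaust $A,B$ in measure. ∎

*Proof of Proposition 7.* Write $M=M_\lambda$. A weak limit $(f_1,f_2,f_3)$ of indicators of null triples satisfies $T=0$. The sets $\{f_i>0\}$ then form a null triple whose measures are at least $\int f_i$. Hence $M$ is upper semicontinuous, and the supremum defining it is attained.

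Suppose that $M(\delta')/\delta'>M(\delta_0)/\delta_0$ for some $\delta'<\delta_0$. Take $p<1$ close to $1$. Since $M(\delta)/\delta^p\to0$ as $\delta\to0$, this function attains its maximum $K>0$ on $(0,\delta_0]$ at some $\delta<\delta_0$.

Let $(A,B,C)$ attain $M(\delta)$. We may replace $A$ by the closed set $\{x:1_B*1_C(x^{-1})=0\}$, and then do the same for $B$. So we may assume that $A$ and $B$ are closed. Let their measures be $\alpha$ and $\beta$, and put $D=\{1_A*1_B>0\}$. Then
$$\alpha^\lambda\beta^{1-\lambda}=K\delta^p,$$
and maximality of $K$ forces $\mu(D)=\delta$.

For small $t>0$ and $0<u<1$, put
$$m_1(u)=\mu\{P_{\lambda^2t}1_A>u\},\qquad m_2(u)=\mu\{P_{(1-\lambda)^2t}1_B>u\},\qquad m_3(u)=\mu\{P_t1_D>u\}.$$
We claim that
$$m_1(u)^\lambda m_2(v)^{1-\lambda}\le K\,m_3(u^\lambda v^{1-\lambda})^p\qquad(t^3<u,v<1).\tag{12}$$

If $m_3(u^\lambda v^{1-\lambda})\le\delta_0$, this follows from Lemma 8 and the definition of $K$. For the other case, recall that the heat kernel has mass $O(e^{-c/t})$ outside any fixed neighbourhood of the identity. Since $A$ and $B$ are closed, we get $m_1(t^3)\le\alpha+o(1)$ and $m_2(t^3)\le\beta+o(1)$ as $t\to0$. So the left side of (12) is at most $K\delta^p+o(1)<K\delta_0^p$. This proves (12).

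Apply the one-dimensional Prékopa–Leindler inequality to (12), in the variables $\log u$ and $\log v$. It gives
$$K\int_0^1m_3^p\ \ge\ (\alpha-t^3)^\lambda(\beta-t^3)^{1-\lambda}=K\delta^p-O(t^3).$$
On the other hand, $\int_0^1m_3=\delta$ and $0\le m_3\le1$. Taylor's formula for $m\mapsto m^p$ therefore gives
$$\int_0^1m_3^p\le\delta^p-\frac{p(1-p)}2\int_0^1(m_3-\delta)^2 .$$
Hence $\int_0^1(m_3-\delta)^2=O(t^3)$.

Let $\omega>0$ be the spectral gap of $-\Delta$ on the connected manifold $G$. Then
$$\int_0^12u\,(\delta-m_3(u))\,du=\delta-\|P_t1_D\|_2^2\ge(1-e^{-2\omega t})\,\delta(1-\delta).$$
The left side is $O(t^{3/2})$ and the right side has order $t$. This is a contradiction for small $t$. ∎

*Proof of Theorem 3.* Choose $\sigma\in(0,\log2)$ with $e^{\sigma/2}>\sqrt2-\varepsilon$. Then choose $k$ and $\eta>0$ with $\sigma+k\eta<\sigma_k$, and put $\delta_0=1-e^{-\eta h}$.

By Theorem 2, for large $h$ every null triple with $\mu(C)\ge e^{-\eta h}$ has $\mu(A)\mu(B)<e^{-\sigma h}$. Thus $M_{1/2}(\delta_0)\le e^{-\sigma h/2}$.

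Let $A,B$ be compact sets of positive measure with $\mu(AB)\le\delta_0$. Proposition 7 gives
$$\sqrt{\mu(A)\mu(B)}\le M_{1/2}\big(\mu(AB)\big)\le\delta_0^{-1}e^{-\sigma h/2}\mu(AB).$$
For large $h$ this implies the theorem. Optimality was shown in the introduction. ∎

## 5. The Brunn–Minkowski inequality

Throughout this section, $h$ is large enough that Theorem 3 gives
$$\mu(AB)\ge\min\big\{\tfrac12,\ 2^{h/4}\sqrt{\mu(A)\mu(B)}\big\}\tag{13}$$
for compact sets, and hence also for open sets.

We use the following case of Tao's Balog–Szemerédi–Gowers theorem for unimodular groups [T2, §5]. There is an absolute constant $C_0\ge1$ with this property: if $U$ is nonempty and open, $K\ge2$, and $\|1_U*1_U\|_2^2\ge\mu(U)^3/K$, then there are open sets $A',B'\subset U$ with
$$\mu(A'),\ \mu(B')\ge K^{-C_0}\mu(U),\qquad\mu(A'B')\le K^{C_0}\mu(U).$$

**Lemma 9 (flattening).** *There is an absolute constant $b\in(0,1)$ such that every probability density $f$ with $N=\|f\|_2^2<\infty$ satisfies*
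$$\|f*f\|_2^2\le64\,N\min\{N,2^{h/4}\}^{-b}.$$

*Proof.* First let $E$ be a set of measure $a>0$, and write $\|1_E*1_E\|_2^2=16a^3/K$. Then $K\ge16$. Apply Tao's theorem to an open set $U\supset E$ with $\mu(U)\le2a$. By (13), either $2aK^{C_0}\ge1/2$ or $K^{2C_0}\ge2^{h/4}$. With $b_0=1/(2C_0)$, we conclude that
$$\|1_E*1_E\|_2^2\le16a^3\max\{a,2^{-h/4}\}^{b_0}.\tag{14}$$

Put $Q=\min\{N,2^{h/4}\}\ge1$ and $L=Q^{b_0/9}$. Split $f=f_-+f_0+f_+$ according to whether $f<N/L$, $N/L\le f\le NL$, or $f>NL$. Then $\|f_-\|_2^2\le N/L$ and $\|f_+\|_1\le1/L$. By Young's inequality,
$$\|f*f-f_0*f_0\|_2\le4\sqrt{N/L}.$$
The set $\{f_0>0\}$ has measure at most $L/N$. So (14) gives
$$\|f_0*f_0\|_2^2\le16(NL)^4(L/N)^3(L/Q)^{b_0}\le16N/L .$$
Hence $\|f*f\|_2^2\le64N/L$, and we may take $b=b_0/9$. ∎

*Proof of Theorem 4.* Let $c>0$ be small in terms of $\rho$, and let $h$ be large in terms of $c$ and $\rho$. Put
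$$m=ch,\qquad u_0=\tfrac c2\log(1/\rho)<1,\qquad\delta_0=\rho^m=e^{-2u_0h}<\tfrac12 .$$
We first show that compact sets $A,B$ of positive measures $\alpha,\beta$ with $\mu(AB)\le\delta_0$ satisfy
$$\alpha^{1/m}+\beta^{1/m}\le\delta_0^{1/m}.\tag{15}$$

Replacing $(A,B)$ by $(B^{-1},A^{-1})$ if necessary, assume that $\alpha\le\beta$. Write $\alpha=e^{-\Lambda h}$. By (13), $\alpha\le2^{-h/4}$, so $\Lambda\ge1/6$.

For a probability density $f$, write $u(f)=h^{-1}\log\|f\|_2^2$. With $b'=b/12$, Lemma 9 gives
$$u(f*f)\le u(f)-b'\min\{u(f),1\}\qquad\text{whenever }u(f)\ge u_0 .$$
Take $f=\alpha^{-2}\,1_{A^{-1}}*1_A$, which has $u(f)\le\Lambda$. Repeated squaring produces a positive integer
$$\ell\le4\,(e^\Lambda/u_0)^{1/b'}\qquad\text{with}\qquad\|f^{*\ell}\|_2^2\le e^{u_0h}.\tag{16}$$

Left convolution by $f$ is positive semidefinite on $L^2(G)$. By the Cauchy–Schwarz inequality,
$$\langle f*1_B,1_B\rangle=\|\alpha^{-1}1_A*1_B\|_2^2\ge\beta^2/\delta_0 .$$
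Jensen's inequality for the spectral measure of the unit vector $\beta^{-1/2}1_B$ now gives
$$\Big(\frac\beta{\delta_0}\Big)^\ell\le\frac1\beta\langle f^{*\ell}*1_B,1_B\rangle\le\|f^{*\ell}\|_2\,\beta^{1/2}\le e^{u_0h/2}\delta_0^{1/2}=\rho^{m/4}.$$
Therefore
$$(\beta/\delta_0)^{1/m}\le\rho^{1/(4\ell)}\le1-\frac{1-\rho}{4\ell}.$$

On the other hand, if $c$ is small enough in terms of $\rho$, then for every $\Lambda\ge1/6$,
$$(\alpha/\delta_0)^{1/m}=\rho^{-1}e^{-\Lambda/c}\le\frac{1-\rho}{16}\big(u_0e^{-\Lambda}\big)^{1/b'}\le\frac{1-\rho}{4\ell}.$$
For the first inequality, once $c<b'$ it suffices to check $\Lambda=1/6$, and $e^{-1/(6c)}$ decays faster than every power of $c$. The second inequality is (16). Adding the last two displays proves (15).

By the weighted AM–GM inequality, (15) implies
$$M_\lambda(\delta_0)\le\big(\lambda^\lambda(1-\lambda)^{1-\lambda}\big)^m\,\delta_0\qquad(0<\lambda<1).$$
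By Proposition 7, the same bound holds with $\delta_0$ replaced by any $\delta\in(0,\delta_0]$.

Finally, let $A,B$ be arbitrary nonempty compact sets, of measures $\alpha,\beta$. If $\alpha\beta=0$ or $\mu(AB)>\delta_0$, the theorem is immediate. Otherwise apply the last bound with
$$\delta=\mu(AB),\qquad\lambda=\frac{\alpha^{1/m}}{\alpha^{1/m}+\beta^{1/m}}.$$
It yields $(\alpha^{1/m}+\beta^{1/m})^m\le\mu(AB)$. ∎
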